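\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\slice}{\operatorname{sl}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\RNC}{$\mathsf{RNC}$}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
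\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\br}{\mathbf{r}}

\title{Parallelize Glauber Dynamics up to a Signed Influence Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu and Yin showed that single-site dynamics can be simulated in parallel, with depth nearly linear in continuous time, when Dobrushin's influence matrix has bounded norm. That matrix records worst-case absolute values and sees no cancellation. For the Sherrington--Kirkpatrick model on $n$ sites its norm is of order $\sqrt n$.

We show that for Glauber dynamics with interactions of bounded arity, it suffices to bound the spectral norm of the \emph{signed} interaction matrix, at each configuration separately. Under this condition the whole trajectory up to time $T$ can be sampled, to inverse-polynomial total variation error, with depth $\tilde O(1+T)$ and polynomial work. No mixing assumption is made, and the theorem covers the Sherrington--Kirkpatrick and mixed $p$-spin models at every temperature. One consequence is an \RNC{} sampler for the high-temperature mixed $p$-spin model, where the best previous depth in total variation was $\tilde O(n^{1/3})$. The main tool is an extension of the Hubbard--Stratonovich transformation to non-quadratic interactions that can be computed in parallel.
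\end{abstract}

\section{Introduction}

Sampling from a Gibbs distribution is a basic task in statistical physics, approximate counting and inference. The usual tool is a Markov chain that changes one coordinate at a time. Let $V$ be a set of $n$ sites, let $Q=\{0,\dots,q-1\}$ be a set of spins, and let $\mu(\sigma)\propto e^{H(\sigma)}$ be a distribution on $Q^V$. Write $\sigma^{v\to a}$ for $\sigma$ with the spin of $v$ replaced by $a$. The continuous-time \emph{Glauber dynamics} for $\mu$ is the following process.
\begin{itemize}
\item Every site has its own Poisson clock of rate $1$. When the clock of $v$ rings in configuration $\sigma$, the site takes spin $a$ with probability proportional to $e^{H(\sigma^{v\to a})}$.
\end{itemize}
About $nT$ updates occur by time $T$, and each may depend on all the earlier ones.

\paragraph{Parallel simulation.}
One would like to simulate these updates in about $T$ parallel rounds. Feng, Hayes and Yin~\cite{FHY21} did so for a class of Metropolis chains, and Liu and Yin~\cite{LY25} proved a general theorem. Let $\boldsymbol\rho(u,v)$ be the largest total variation distance by which changing the spin of $u$ can move the update distribution of $v$. This is \emph{Dobrushin's influence matrix}. If $\|\boldsymbol\rho\|_s\le\rho$ in some induced $\ell_s$ norm, their algorithm simulates any single-site dynamics exactly, for polynomially bounded time $T$, with depth $O(\rho(T+\log n))$.

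The hypothesis has since been relaxed in particular settings. Chen, Liu, Yin and Zhang~\cite{CLYZ25} require an $\ell_1$ contraction only on typical configurations. Miao and Yin~\cite{MY26} use the structure of matchings to reach depth $\tilde O(\sqrt n)$ at every degree. These arguments do not use cancellation between interactions.

Cancellation is essential for spin glasses. In the Sherrington--Kirkpatrick (SK) model the couplings are independent Gaussians of variance $\beta^2/n$. The coupling matrix has spectral norm about $2\beta$, but $\|\boldsymbol\rho\|_s=\Theta(\sqrt n)$ for fixed $\beta$. For \emph{mixing}, conditions of spectral type now reach far beyond Dobrushin's~\cite{BB19,ABXY24,AJKPV24}. We ask whether the same holds for \emph{simulation}.

\subsection{Our Results}

\paragraph{The signed criterion.}
Let $Q^*=Q\setminus\{0\}$.

\begin{definition}[signed interaction matrix]
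For $\sigma\in Q^V$, let $J^\sigma$ be the symmetric matrix indexed by $V\times Q^*$ with entries
\[
J^\sigma_{(u,a),(v,b)}=H(\sigma^{u\to a,v\to b})-H(\sigma^{u\to a,v\to 0})-H(\sigma^{u\to 0,v\to b})+H(\sigma^{u\to 0,v\to 0})
\]
for $u\ne v$, and zero for $u=v$.
\end{definition}

Thus $J^\sigma$ records, with signs, the influence of $u$ on the log-odds of the update at $v$.

\begin{condition}\label{cond}
The function $H$ is a sum of terms that each involve at most $p$ sites. For every $\sigma$, the matrix $J^\sigma$ has spectral norm at most $\lambda$, and its rows have Euclidean norm at most $\gamma$.
\end{condition}

One can always take $\gamma=\lambda$. No absolute values are taken, and the maximum over $\sigma$ is outside the norm. Throughout, $p\ge2$ and $q\ge2$ are constants, and $\tilde O$ hides factors polylogarithmic in $n,T,\lambda,\gamma$ and $1/\varepsilon$.

\paragraph{Main theorem.}

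\begin{theorem}[informal]\label{thm:informal}
Assume Condition~\ref{cond}. From any initial configuration, the trajectory of the Glauber dynamics up to time $T$ can be sampled within total variation distance $\varepsilon$ with depth
\[
\tilde O\bigl(1+(1+\lambda+\gamma^2)\,T\bigr)
\]
and work polynomial in $n,T,\lambda,\gamma$ and $1/\varepsilon$.
\end{theorem}

The formal statement, Theorem~\ref{thm:formal}, also allows arbitrary hard constraints on a sparse graph.

\begin{remark}[comparison with \cite{LY25}]
Consider an Ising model $H(x)=\frac12x^{\mathsf T}Ax+\langle h,x\rangle$ on $\{\pm1\}^V$, with couplings and fields bounded by a constant. Then $\boldsymbol\rho(u,v)=\Theta(|A_{uv}|)$, since the other spins can be chosen greedily to keep the field at $v$ bounded. So the hypothesis of Liu and Yin forces the matrix $(|A_{uv}|)$ to have bounded spectral norm. We need this only for $A$, because $J^\sigma=4A$. The two norms can differ by a factor of order $\sqrt n$. Also, one can take $\lambda+\gamma^2=O(\|\boldsymbol\rho\|_\infty)$, so the linear dependence on this Dobrushin norm is retained.

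Theorem~\ref{thm:informal} does not contain the theorem of Liu and Yin. Their simulation is exact, uses a near-linear number of processors, and accepts arbitrary update rules, including dense hard constraints. Ours is approximate, is specific to heat-bath updates, and has large polynomial and polylogarithmic overheads.
\end{remark}

\paragraph{Consequences for sampling.}
If $\lambda$ and the continuous mixing time are both polylogarithmic, Theorem~\ref{thm:informal} gives an \RNC{} sampler, meaning one with depth $\operatorname{polylog}(n/\varepsilon)$, work $\operatorname{poly}(n/\varepsilon)$ and total variation error $\varepsilon$. For small $\lambda$ no separate mixing assumption is needed.

\begin{corollary}\label{cor:small}
If $q=2$ and Condition~\ref{cond} holds with $\lambda\le1$, then $\mu$ has an \RNC{} sampler. Its partition function can be approximated within a factor $1\pm\varepsilon$, with probability at least $3/4$, with the same resources.
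\end{corollary}

\paragraph{Spin glass samplers.}
The mixed $p$-spin model on $\{\pm1\}^V$ has Hamiltonian
\[
H(x)=\sum_{k=2}^p\frac{\beta_k\sqrt{k!}}{n^{(k-1)/2}}\sum_{I\subseteq V,\,|I|=k}g_I\prod_{v\in I}x_v+\langle h,x\rangle,
\]
where the $g_I$ are independent standard Gaussians and $h$ is any fixed external field. The SK model at inverse temperature $\beta$ is the case $p=2$, $\beta_2=\beta/\sqrt2$.

\begin{corollary}\label{cor:glass}
Fix $p$ and $\beta_2,\dots,\beta_p\ge0$. The following hold with probability $1-o(1)$ over the $g_I$.
\begin{enumerate}
\item At every temperature, the Glauber dynamics can be simulated up to time $T$ with depth $\tilde O(1+T)$ and polynomial work.
\item If $\sum_k\beta_k\sqrt{k^3\log k}$ is below the absolute constant of~\cite{AJKPV24}, then $\mu$ has an \RNC{} sampler.
\item The SK model has an \RNC{} sampler for $\beta<1/2$, and for $\beta<1$ when $h=0$.
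\end{enumerate}
\end{corollary}

In the regime of item 2, Lee~\cite{Lee24} obtained depth $\tilde O(\sqrt n)$. Anari, Das and Haqi~\cite{ADH26} improved this to $\tilde O(n^{1/3})$, with work only polylogarithmic in $1/\varepsilon$. They reached polylogarithmic depth with a weaker guarantee, in normalized Wasserstein distance. For the SK model an \RNC{} sampler was known for $\beta<1/4$~\cite{CLYZ25}. Item 3 combines Theorem~\ref{thm:informal} with the mixing bounds of two recent preprints~\cite{Wan26,OAI26}. Nothing else in this paper depends on them.

\subsection{Related Work in Gaussian Decompositions}

The Hubbard--Stratonovich transformation~\cite{Hub59} writes a model with quadratic $H$ as a continuous mixture of product distributions. At high temperature the mixing measure is log-concave~\cite{BB19}. The Ising sampler of~\cite{CLYZ25} rests on this decomposition, and~\cite{ADH26} uses that sampler as a proposal for the quadratic part of a $p$-spin model. These algorithms sample the stationary distribution. We decompose the law of a short \emph{trajectory}, which is not quadratic even when $H$ is.

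Several ingredients are borrowed. Our mixing measure comes from Polchinski's renormalization equation (see~\cite{BBD24}), which we solve in the backward direction. We control the solution through its Legendre transform, the \emph{effective action}, which obeys Wetterich's equation~\cite{Wet93}. The auxiliary variable paired with each local field is a response field in the sense of~\cite{MSR73}. Traces are estimated with random signs, as in~\cite{Hut89}. Parallel Picard iteration for Langevin dynamics is due to Shen and Lee~\cite{SL19}, and it was applied to discrete sampling in~\cite{AHLVXY23,ACV24}, given a counting oracle. Lee~\cite{Lee24} weakens interactions by passing to a random subset of sites, and our estimate for this step follows the method of Rudelson and Vershynin~\cite{RV07}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{The dynamics.}
We treat a slightly larger class of chains. Let $G$ be a graph on $V$ of maximum degree $\Delta$. For each $v$ and $\sigma$, let $\psi_v^\sigma:Q\to\R_{\ge0}$ be a nonzero function that depends on $\sigma$ only through the spins of $v$ and its neighbors. An update at $v$ chooses spin $a$ with probability proportional to
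\begin{equation}\label{eq:rule}
\psi_v^\sigma(a)\,e^{H(\sigma^{v\to a})}.
\end{equation}
Glauber dynamics is the case $\psi\equiv1$, $\Delta=0$. A \emph{schedule} lists the times and sites of the updates. A \emph{trajectory} also lists their outcomes.

\paragraph{Polynomial extension.}
Encode $\sigma$ by the vector $z(\sigma)\in\{0,1\}^{V\times Q^*}$ with $z(\sigma)_{v,a}=\mathbf 1[\sigma_v=a]$. Then $H$ extends uniquely to a polynomial $H(z)$ that is affine in each block $z_v$. It has degree at most $p$, and
\[
\partial_{v,a}H(z(\sigma))=H(\sigma^{v\to a})-H(\sigma^{v\to0}),\qquad \nabla^2H(z(\sigma))=J^\sigma.
\]

\paragraph{Notation.}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm, and $\varphi$ for the standard Gaussian density in any dimension. Let $\D_R=\{w\in\C^d:\|w\|_\infty\le R\}$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear. For $0<\varepsilon\le1/2$ put
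\[
L=1+\Delta+\lambda+\gamma^2,\qquad \Lambda=\bigl\lceil C_0\log\bigl(nL(T+2)/\varepsilon\bigr)\bigr\rceil .
\]
Implied constants depend only on $p$ and $q$, and $C_0$ is sufficiently large in terms of them. In particular $\Lambda$ is large and $n^p\le e^\Lambda$. A computation is \emph{fast} if it has depth $\Lambda^{O(1)}$ and work $e^{O(\Lambda)}$.

\paragraph{Standard tools.}
Call a density $e^{-U}$ \emph{strongly log-concave} if $U(w)-|w|^2/4$ is convex.

\begin{fact}[see \cite{BGL14}]\label{fact:lc}
Under a strongly log-concave density $e^{-U}$ with Lipschitz $\nabla U$, we have $\E\nabla U=0$, and every $2$-Lipschitz $f$ satisfies $\Pr[|f-\E f|\ge t]\le2e^{-t^2/16}$.
\end{fact}

\begin{fact}[Wells \cite{Wel73}]\label{fact:wells}
Let $f$ be smooth near a convex set $\cB\subset\R^d$, with $\|\nabla^2f\|\le a$ on $\cB$. Some function on $\R^d$ with $3a$-Lipschitz gradient has the same values and gradients as $f$ on $\cB$.
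\end{fact}

Indeed, Wells's theorem gives an extension with $M$-Lipschitz gradient provided that, for all $x,y\in\cB$,
\[
f(y)-f(x)-\tfrac12\langle\nabla f(x)+\nabla f(y),y-x\rangle\le\tfrac M4|x-y|^2-\tfrac1{4M}|\nabla f(x)-\nabla f(y)|^2 .
\]
The left side is at most $\frac a2|x-y|^2$, and for $M=3a$ the right side is at least $\frac{2a}3|x-y|^2$.

\begin{fact}\label{fact:random}
Let $\chi_i\in\{0,1\}$ be independent with means at most $\tau$, and let $g_i$ be independent uniform signs.
\begin{enumerate}
\item[(a)] If $A$ has at most $e^\Lambda$ rows, then the $L^\Lambda$ norm of $\|A\operatorname{diag}(\chi)\|$ is $O(\sqrt\tau\|A\|+\sqrt\Lambda\max_j|Ae_j|)$.
\item[(b)] For a bounded set $\mathcal U$ of real vectors,
\[
\Bigl\|\sup_{u\in\mathcal U}\sum_i\chi_i|u_i|\Bigr\|_{L^\Lambda}\le\tau\sup_{u\in\mathcal U}\|u\|_1+4\Bigl\|\sup_{u\in\mathcal U}\Bigl|\sum_ig_i\chi_iu_i\Bigr|\Bigr\|_{L^\Lambda}.
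\]
\end{enumerate}
\end{fact}

Part (a) is the integrated matrix Chernoff bound~\cite{Tro12}. Part (b) is symmetrization followed by the contraction principle~\cite[Lemma 6.3 and Theorem 4.12]{LT91}. We also use that a maximum of at most $e^\Lambda$ random variables has $L^\Lambda$ norm at most $e$ times the largest of their $L^\Lambda$ norms.

\paragraph{Computation model.}
We use a randomized PRAM with unit-cost real arithmetic, elementary functions, and uniform and Gaussian random variables. The term \RNC{} refers to this model. The input consists of the tables of the terms of $H$, the graph $G$, an oracle for $\psi$, and the bounds $\lambda,\gamma$.

\section{A Continuous Iterative Algorithm for Simulating Markov Chain}\label{sec:alg}

Liu and Yin guess the outcomes of all updates and correct them simultaneously until nothing changes. Heuristically, this fails for the SK model because $k$ wrong guesses move each field by about $\sqrt{k/n}$, and so cause about $\sqrt{kn}$ wrong guesses in the next round. We iterate on continuous variables instead, where errors contract in Euclidean norm. The spins are drawn only at the end.

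Put $\theta=\Lambda^{-8p}$ and $\tau=\Lambda^{-17p}/L$. This section simulates one time window of length at most $\tau$, starting from an arbitrary configuration $\sigma^1$. Let the schedule of the window update the sites $v_1,\dots,v_N$, in this order. We may assume $N\ge1$. Our task is to sample the outcomes $x\in Q^N$.

\paragraph{Strong and weak interactions.}
Let $z^*=z(\sigma^1)$, and let $\cJ^{(k)}=\nabla^kH(z^*)$ for $2\le k\le p$. Write $\cJ^{(k)}=\cS^{(k)}+\cW^{(k)}$, where the \emph{strong} part $\cS^{(k)}$ consists of the entries of modulus greater than $\theta$. Form $G'$ from $G$ by joining any two sites that occur together in a strong entry. Two updates belong to the same \emph{cluster} if their sites are in the same component of the subgraph of $G'$ induced by $\{v_1,\dots,v_N\}$.

Given $x$, let $\sigma^t$ be the configuration just before update $t$. Define the scaled increments
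\[
b_t(x)=\Lambda^{-1}\bigl(z(\sigma^{t+1})-z(\sigma^t)\bigr)_{v_t}\in\R^{Q^*}.
\]
For $w'\in\C^{[N]\times Q^*}$, let $E_tw'\in\C^{V\times Q^*}$ be the vector whose block $v$ is $\sum_{s<t:\,v_s=v}w'_s$. Then $z(\sigma^t)-z^*=\Lambda E_tb(x)$. Define the polynomial map $\delta$ by
\[
\delta_{t,a}(w')=\sum_{k=2}^p\frac{\Lambda^k}{(k-1)!}\,\cW^{(k)}(e_{v_t,a},E_tw',\dots,E_tw').
\]
By Taylor expansion of $\partial_{v_t,a}H$ at $z^*$, update $t$ has distribution $P_t(\cdot\mid x,\Lambda^{-1}\delta_t(b(x)))$, where
\[
P_t(a\mid x,h)=\frac{\psi_t(a\mid x)e^{h_a}}{\sum_{a'}\psi_t(a'\mid x)e^{h_{a'}}}\qquad(h\in\C^{Q^*},\ h_0=0).
\]
Here $\psi_t(a\mid x)$ collects $\psi_{v_t}^{\sigma^t}(a)$ and the exponentials of the constant and strong Taylor terms. It depends only on earlier outcomes in the cluster of $t$. Likewise $b_t(x)$ depends only on that cluster. Clusters therefore interact only through $\delta$.

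Let $d=2(q-1)N$. For $w=(w',w'')\in\C^d$, split into equal halves, define
\[
\Phi(w)=\langle w'',\delta(w')\rangle .
\]
Call the schedule \emph{good} if every cluster has at most $2\Lambda$ updates and $\|\nabla^2\Phi\|\le\Lambda^{-2}$ on $\D_{\Lambda^4}$. The first requirement implies $d\le e^\Lambda$.

\begin{lemma}[random schedules are good]\label{lem:good}
The schedule is good with probability $1-O(e^{-\Lambda})$.
\end{lemma}

\paragraph{Smoothing the updates.}
We want each update to read its weak field through Gaussian noise. An imaginary shift cancels the bias that this would cause. Let $\zeta_t\in\R^{Q^*}$ be independent standard Gaussian vectors, with each coordinate clipped to $[-\Lambda/2,\Lambda/2]$. For $\eta\in\R^{[N]\times Q^*}$ define
\begin{gather*}
\widetilde P_t(a\mid x,\eta_t)=\operatorname{Re}P_t\bigl(a\mid x,\Lambda^{-1}(\eta_t+i\zeta_t)\bigr),\qquad
\nu_\eta(x)=\prod_t\widetilde P_t(x_t\mid x,\eta_t),\\
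\pi(x)=\int\nu_\eta(x)\,\varphi\bigl(\eta-\delta(b(x))\bigr)\,d\eta .
\end{gather*}

\begin{lemma}[smoothing]\label{lem:smooth}
Each $\widetilde P_t(\cdot\mid x,\eta_t)$ is a probability distribution with the same support as $\psi_t(\cdot\mid x)$. On this support, the first and second partial derivatives of $\log\widetilde P_t$ in $\eta_t$ are $O(\Lambda^{-1})$ and $O(\Lambda^{-2})$. Moreover $\pi$ is a probability distribution, and its average over $\zeta$ is within total variation distance $Nqe^{-\Lambda^2/8}$ of the true law of the outcomes.
\end{lemma}

\paragraph{A mixture of products.}
Now fix a good schedule and $\zeta$, and consider only those $x$ with $\prod_t\psi_t(x_t\mid x)>0$. For $Y=(y,\eta)\in\R^d$ put
\[
\ell_x(Y)=\log\nu_\eta(x)+\langle y,b(x)\rangle-\tfrac12|b(x)|^2,\qquad
Z(Y)=\sum_xe^{\ell_x(Y)},\qquad \pi^Y(x)=\frac{e^{\ell_x(Y)}}{Z(Y)}.
\]
The distribution $\pi^Y$ is a product over clusters. Enumerating the at most $q^{2\Lambda}$ outcomes of each cluster gives fast algorithms for sampling from $\pi^Y$ and for computing $\nabla\log Z$.

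The Hessian of $\log Z$ equals $\E\nabla^2\ell_x+\operatorname{Cov}(\nabla\ell_x)$, with $x\sim\pi^Y$. It is block diagonal with blocks of dimension $O(\Lambda)$, and each partial derivative of $\ell_x$ is $O(\Lambda^{-1})$. Hence
\begin{equation}\label{eq:logZ}
|\nabla\log Z|\le\sqrt d,\qquad\|\nabla^2\log Z\|=O(\Lambda^{-1}).
\end{equation}

The next theorem, proved in Section~\ref{sec:decomp}, is the core of the paper.

\begin{theorem}[Gaussian decomposition]\label{thm:decomp}
There are $u:\R^d\to\R$ and $F:\R^d\to\R^d$ such that the following hold for the probability density $\varrho(Y)\propto\varphi(Y)e^{u(Y)}Z(Y)$.
\begin{enumerate}
\item The mixture $\int\pi^Y\varrho(Y)\,dY$ is within total variation distance $O(e^{-\Lambda})$ of $\pi$.
\item Both $\nabla u$ and $F$ are $O(\Lambda^{-2})$-Lipschitz, $|\nabla u(0)|\le e^{O(\Lambda)}$, and $\E_\varrho|F-\nabla u|\le e^{-2\Lambda}$.
\item A fast randomized algorithm, given any $Y$, returns $\widehat F(Y)$ with $\E|\widehat F(Y)-F(Y)|\le e^{-2\Lambda}$.
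\end{enumerate}
\end{theorem}

Algorithm~\ref{alg} samples $\varrho$ by Picard iteration on the Langevin equation. In it, $K=C_1\Lambda$ for a large integer constant $C_1$, the mesh is $\kappa=2^{-K}$, and $s,s'$ range over the multiples of $\kappa$ in $[0,K]$. Every call to $\widehat F$ uses fresh randomness.

\begin{algorithm}[ht]
draw the schedule and find the clusters; abort if some cluster has more than $2\Lambda$ updates\;
draw $\zeta$, and draw $U_s=\sqrt2\int_0^se^{-(s-r)}dW_r$ for all $s$, where $W$ is a Brownian motion in $\R^d$\;
set $Y^{(0)}_s\gets0$ for all $s$\;
\For{$k=1,\dots,K$}{
for all $s$ in parallel, set $Y^{(k)}_s\gets U_s+(e^\kappa-1)\sum_{s'<s}e^{-(s-s')}\,(\widehat F+\nabla\log Z)(Y^{(k-1)}_{s'})$\;
}
\Return the schedule and a sample $x\sim\pi^Y$, where $Y=Y^{(K)}_K$\;
\caption{Simulation of one window}\label{alg}
\end{algorithm}

\begin{lemma}[fast convergence]\label{lem:converge}
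Given a good schedule and $\zeta$, the law of the output $x$ is within total variation distance $O(e^{-\Lambda})$ of $\pi$.
\end{lemma}

We prove Lemmas~\ref{lem:good}, \ref{lem:smooth} and \ref{lem:converge} in turn.

\subsection{Random Schedules Are Good}

Let $\cA$ be a real tensor of order $k\ge2$. Define $\|\cA\|_*$ as the supremum of $|\cA(a^1,\dots,a^k)|$ over real vectors of which some two have Euclidean norm at most $1$ and the rest have sup norm at most $1$. Allowing complex vectors costs a factor at most $2^k$. Let $\slice(\cA)$ be the largest Frobenius norm of a slice obtained by fixing one index, and let $\max|\cA|$ be the largest modulus of an entry. Put
\[
\size(\cA)=\tau\|\cA\|_*+\sqrt\tau\,\slice(\cA)+\max|\cA| .
\]

\begin{lemma}[random restriction]\label{lem:restrict}
Let $\cA$ have order $2\le k\le p$, with each index taking at most $n$ values. For each slot and each index value, independently, keep that value with probability at most $\tau$. Let $\cA'$ be the restriction of $\cA$ to the kept values. Then the $L^\Lambda$ norm of $\|\cA'\|_*$ is $O(\Lambda^{k-1})\size(\cA)$.
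\end{lemma}

\begin{proof}
For $k=2$, apply Fact~\ref{fact:random}(a) to the columns, conditionally on the kept rows. Apply it again to the rows of $\cA$ and to the entries of each single column. This gives the bound $O(\tau\|\cA\|+\sqrt{\tau\Lambda}\,\slice(\cA)+\Lambda\max|\cA|)$.

Let $k\ge3$. It suffices to bound the supremum in which slots $1$ and $2$ carry the Euclidean vectors. Let $\chi$ indicate the kept values in slot $k$, and condition on the other slots. Optimizing over $a^k$ gives
\[
\sup_{a^1,\dots,a^{k-1}}\sum_i\chi_i\,|\cA(a^1,\dots,a^{k-1},e_i)|,
\]
where $a^1,\dots,a^{k-1}$ are supported on kept values. Let $\cA_1=\sum_ig_i\chi_i\cA(\cdot,\dots,\cdot,e_i)$, a tensor of order $k-1$, and let $\cA_1'$ be its restriction. By Fact~\ref{fact:random}(b), the $L^\Lambda$ norm of the display is at most $\tau\|\cA\|_*$ plus four times the $L^\Lambda$ norm of $\|\cA_1'\|_*$.

We have $\|\cA_1\|_*\le\|\cA\|_*$. The Khintchine--Kahane inequality, applied to each slice, and Bernstein's inequality, applied to each entry, give
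\[
\|\slice(\cA_1)\|_{L^\Lambda}=O\bigl(\sqrt\Lambda\,\slice(\cA)\bigr),\qquad
\bigl\|\max|\cA_1|\bigr\|_{L^\Lambda}=O\bigl(\sqrt{\tau\Lambda}\,\slice(\cA)+\Lambda\max|\cA|\bigr).
\]
So $\|\size(\cA_1)\|_{L^\Lambda}=O(\Lambda)\size(\cA)$. Apply the induction hypothesis to $\cA_1$, conditionally on $g$ and $\chi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
\emph{Step 1: higher derivatives.} On the convex hull of the points $z(\sigma)$, the matrix $\nabla^2H$ is a convex combination of the $J^\sigma$, because it is affine in each block. This hull contains the cube $[0,1/q]^{V\times Q^*}$. Let $c$ be the center of the cube, and let $a^3,\dots,a^k$ have sup norm at most $1$. The matrix-valued polynomial
\[
(s_2,\dots,s_k)\longmapsto\nabla^2H\Bigl(c+s_2(z^*-c)+\sum_{i\ge3}s_ia^i\Bigr)
\]
has degree at most $p$. When all $|s_i|\le1/(2pq)$, it has norm at most $\lambda$ and row norms at most $\gamma$. By interpolation, its mixed derivative in $s_3,\dots,s_k$ at $(1,0,\dots,0)$ is a fixed linear combination of such values. Thus $\cJ^{(k)}(\cdot,\cdot,a^3,\dots,a^k)$ has norm $O(\lambda)$ and row norms $O(\gamma)$. Average the squared row norms over independent sign vectors $a^i$. By symmetry of $\cJ^{(k)}$, we get
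\[
\|\cJ^{(k)}\|_*=O(\lambda),\qquad\slice(\cJ^{(k)})=O(\gamma).
\]
Each index therefore lies in $O(\gamma^2/\theta^2)$ strong entries, whose moduli sum to $O(\gamma^2/\theta)$. So the maximum degree of $G'$ is at most $\Delta'=O(L/\theta^2)$, where we take $\Delta'\ge1$, and the Schur test gives $\|\cS^{(k)}\|_*=O(\gamma^2/\theta)$. Since $\tau L=\theta^2\Lambda^{-p}$, we conclude that $\Delta'\tau=O(\Lambda^{-p})$ and $\size(\cW^{(k)})=O(\theta)$.

\emph{Step 2: clusters.} The numbers $N_v$ of updates at the sites are independent Poisson variables with mean at most $\tau$, so $\E[e^{N_v};N_v\ge1]\le4\tau$. At most $(e\Delta')^j$ connected sets of $j$ sites contain a given site. Hence the expected sum of $e^{|\mathcal C|}$ over all clusters $\mathcal C$ is at most $n\sum_{j\ge1}(4e\Delta'\tau)^j\le n$. Some cluster exceeds $2\Lambda$ updates with probability at most $ne^{-2\Lambda}\le e^{-\Lambda}$.

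\emph{Step 3: restriction.} Let $\cW^{(k)}_S$ be the restriction of $\cW^{(k)}$ to the set $S$ of updated sites. Nonzero entries of $\cW^{(k)}$ involve $k$ distinct sites. Color the sites independently and uniformly with $k$ colors. Then $\cW^{(k)}$ is $k^k$ times the expectation of its part in which slot $i$ has color $i$ for all $i$. Split that part into $(q-1)^k$ pieces according to the spin labels. Each piece has size $O(\theta)$, and $S$ restricts its slots independently. Lemma~\ref{lem:restrict} with Minkowski's and Markov's inequalities gives, with probability $1-O(e^{-\Lambda})$,
\[
\|\cW^{(k)}_S\|_*=O(\Lambda^{k-1}\theta)\quad\text{for all }k.
\]

\emph{Step 4: time ordering.} Assume the events of Steps 2 and 3. As in the classical bound for triangular truncation~\cite{KP70}, Fourier expansion on $\mathbb Z_{2N}$ writes $\mathbf 1[s<t]$, for $s,t\in[N]$, as a combination of characters of $t-s$. The moduli of the coefficients sum to $O(\log2N)=O(\Lambda)$. Therefore the form
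\[
(a^1,\dots,a^k)\longmapsto\sum_{t,a}a^1_{t,a}\,\cW^{(k)}(e_{v_t,a},E_ta^2,\dots,E_ta^k)
\]
is a combination, of total weight $O(\Lambda^{k-1})$, of forms $\cW^{(k)}_S(E_{N+1}\tilde a^1,\dots,E_{N+1}\tilde a^k)$. Here $\tilde a^i$ is $a^i$ multiplied coordinatewise by phases. The map $E_{N+1}$ has norm at most $2\Lambda$ on both $\ell_2$ and $\ell_\infty$. So the displayed form has $\|\cdot\|_*$ norm $O(\Lambda^{3k-2}\theta)$. It follows that on $\D_{\Lambda^4}$,
\[
\|\nabla^2\Phi\|=O\Bigl(\sum_{k=2}^p\Lambda^k\cdot\Lambda^{4(k-2)}\cdot\Lambda^{3k-2}\theta\Bigr)=O(\Lambda^{-10}).\qedhere
\]
\end{proof}

\subsection{Accuracy of Smoothing}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Abbreviate $P(a)=P_t(a\mid x,h)$, and suppose $\|\operatorname{Im}h\|_\infty\le1/2$. The nonzero terms of the denominator of $P(a)$ have arguments in $[-\frac12,\frac12]$. So the denominator also has its argument there, and its modulus is at least $\cos\frac12$ times its value at $\operatorname{Re}h$. Hence $P(a)$ is holomorphic near this region and $|P(a)|\le2$. If $\psi_t(a\mid x)>0$, then $P(a)$ is nonzero with argument in $[-1,1]$, so $\operatorname{Re}P(a)\ge|P(a)|/2$. The real parts sum to $1$. The identity $\partial_{h_{a'}}P(a)=P(a)(\mathbf 1[a=a']-P(a'))$ bounds the first and second derivatives of $P(a)$ by $O(|P(a)|)$. This proves the claims about $\widetilde P_t$.

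Under $\pi$, outcome $t$ is drawn from $\widetilde P_t(\cdot\mid x,\delta_t(b(x))+\xi_t)$, where $\xi_t$ is a fresh standard Gaussian vector. This depends only on earlier outcomes, so $\pi$ is a probability distribution. Let $\zeta_t^0$ be $\zeta_t$ before clipping. The event $\|\xi_t+i\zeta^0_t\|_\infty\le\Lambda/2$ fails with probability at most $qe^{-\Lambda^2/8}$. Conditioned on it, no clipping occurs, and the coordinates of $\xi_t+i\zeta_t$ are independent and rotation invariant. By the mean value property, the conditional average of $\widetilde P_t$ is then exactly $P_t(\cdot\mid x,\Lambda^{-1}\delta_t(b(x)))$. Sum the errors over $t$.
\end{proof}

\subsection{Fast Convergence}

\begin{proof}[Proof of Lemma~\ref{lem:converge}]
Put $\Psi=u+\log Z$. By \eqref{eq:logZ} and Theorem~\ref{thm:decomp}, both $\nabla\Psi$ and $F+\nabla\log Z$ are $\frac12$-Lipschitz. The density $\varrho$ is strongly log-concave, with mode within $2|\nabla\Psi(0)|$ of the origin. So $M:=\E_\varrho|Y|\le e^{O(\Lambda)}$.

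Let $Y_s$ be the stationary Langevin diffusion for $\varrho$, driven by the Brownian motion of the algorithm:
\[
Y_s=e^{-s}Y_0+U_s+\int_0^se^{-(s-r)}\nabla\Psi(Y_r)\,dr,\qquad Y_0\sim\varrho.
\]
Let $\underline r$ be the last grid point not exceeding $r$. By stationarity, $\E|Y_r-Y_{\underline r}|\le e^{O(\Lambda)}\sqrt\kappa\le e^{-2\Lambda}$ when $C_1$ is large. The sum in Algorithm~\ref{alg} is the same integral with $\nabla\Psi(Y_r)$ replaced by $(\widehat F+\nabla\log Z)(Y^{(k-1)}_{\underline r})$. So the errors $\epsilon_k(s)=\E|Y^{(k)}_s-Y_s|$ satisfy $\epsilon_0(s)=M$ and
\[
\epsilon_k(s)\le Me^{-s}+\int_0^se^{-(s-r)}\Bigl(\tfrac12\epsilon_{k-1}(\underline r)+3e^{-2\Lambda}\Bigr)dr .
\]
Since $\int_0^se^{-(s-r)}e^{-\underline r/4}dr\le\frac32e^{-s/4}$, induction gives
\[
\epsilon_k(s)\le4Me^{-s/4}+2^{-k}M+6e^{-2\Lambda}.
\]
Thus $\epsilon_K(K)\le7e^{-2\Lambda}$ for large $C_1$. Finally, $|\nabla\ell_x|\le\sqrt d$, so $Y\mapsto\pi^Y$ is $\sqrt d$-Lipschitz in total variation. The lemma follows from item 1 of Theorem~\ref{thm:decomp}.
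\end{proof}

\section{Gaussian Decomposition via Effective Action}\label{sec:decomp}

To prove Theorem~\ref{thm:decomp}, we look for a function $u$ with
\[
\int\varphi(y-b)\,e^{u(y,\eta)}\,dy\approx\exp\Bigl(\langle\eta,\delta(b)\rangle-\tfrac12|\delta(b)|^2\Bigr).
\]
This amounts to running the heat equation backward. A direct expansion of $u$ differentiates $\Phi$ along vectors such as $\nabla\Phi$. These may have very large coordinates, whereas our bound on $\Phi$ holds only on an $\ell_\infty$ ball. The effective action avoids the problem. In its expansion every direction is a bounded matrix applied to a random sign vector, and so has small coordinates.

Put $\alpha=\Lambda^{-2}$ and $\cB=[-\Lambda,\Lambda]^d$. Let $\Pi$ be the projection onto the first half of the coordinates, and let $\Sigma_r=r\Pi+(I-\Pi)$.

\begin{lemma}[effective action]\label{lem:action}
There is a real polynomial $\Gamma_r(w)$ in $r$ and $w$, with $\Gamma_0=\Phi$, such that the following hold for $w\in\cB$. Write $A=\nabla^2\Gamma_r(w)$.
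\begin{enumerate}
\item For complex $|r|\le2$, we have $\|A\|\le\frac43\alpha$ and $|\Gamma_r(w)|+|\nabla\Gamma_r(w)|\le e^{O(\Lambda)}$.
\item For $r\in[0,1]$, we have $\bigl|\partial_r\Gamma_r(w)+\frac12\tr[\Pi A(I+\Sigma_rA)^{-1}]\bigr|\le e^{-\Lambda}$.
\item A fast algorithm returns an unbiased estimate of $\nabla\Gamma_1(w)$ with second moment $e^{O(\Lambda)}$.
\end{enumerate}
\end{lemma}

\subsection{Computing the Effective Action}

An \emph{$(R,a)$-estimator} for a polynomial $f$ is a randomized procedure that, given $w\in\D_R$, returns a matrix $A$ with $\E A=\nabla^2f(w)$ and $\E\|A\|^2\le a^2$. Different calls use independent randomness. The existence of such an estimator implies $\|\nabla^2f\|\le a$ on $\D_R$.

\begin{lemma}[one loop]\label{lem:loop}
Suppose $f_i$ has an $(R,a_i)$-estimator $\mathsf{Est}_i$ for $1\le i\le k$, where $R\ge\Lambda^2$. Let $M_0,\dots,M_{k-1}$ be matrices of norm at most $2$, and let
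\[
f=\tr\bigl[M_0(\nabla^2f_1)M_1(\nabla^2f_2)\cdots M_{k-1}(\nabla^2f_k)\bigr],\qquad\bar a=\prod_i(2a_i).
\]
Then $f$ has an $(R-\Lambda^2,\,O(k^2\Lambda^{-3})\bar a)$-estimator that calls each $\mathsf{Est}_i$ four times. It also returns an unbiased estimate of $\nabla f(w)$ with $L^2$ norm at most $kd\bar a$. The first call to each $\mathsf{Est}_i$ is at $w$, and the other three depend only on the results of the first calls to the $\mathsf{Est}_m$ with $m\ne i$.
\end{lemma}

\begin{proof}
Draw a uniform $g\in\{\pm1\}^d$ and compute $A_i=\mathsf{Est}_i(w)$. Put
\[
\bl_i=(g^{\mathsf T}M_0A_1\cdots A_{i-1}M_{i-1})^{\mathsf T},\qquad\br_i=M_iA_{i+1}\cdots M_{k-1}A_kg,
\]
with $\br_k=g$. Draw all $c_i,c_i'$ independently and uniformly from the complex circles of radii $\Lambda^2/(2\|\bl_i\|_\infty)$ and $\Lambda^2/(2\|\br_i\|_\infty)$ about $0$. Compute
\[
D_i=\frac{\mathsf{Est}_i(w+c_i\bl_i)}{c_i},\qquad
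D_i'=\frac{\mathsf{Est}_i(w+c_i'\br_i)}{c_i'},\qquad
D_i''=\frac{\mathsf{Est}_i(w+c_i\bl_i+c_i'\br_i)}{c_ic_i'}.
\]
A matrix is set to zero if one of its direction vectors is zero. All the query points lie in $\D_R$. Return the Hessian estimate
\[
\sum_iD_i''+\sum_{i<j}(X_{ij}+X_{ij}^{\mathsf T}),\qquad X_{ij}=D_iM_iA_{i+1}\cdots A_{j-1}M_{j-1}D_j',
\]
and the gradient estimate $\sum_iD_i\br_i$.

Condition on $g$ and all $A_m$. By Cauchy's formula, the means of $D_i,D_i',D_i''$ are $\nabla^3f_i(w)[\bl_i]$, $\nabla^3f_i(w)[\br_i]$ and $\nabla^4f_i(w)[\bl_i,\br_i]$. Matrices with different indices $i$ are conditionally independent. In the resulting conditional mean of each term, every $A_m$ occurs at most once, so averaging replaces it by $\nabla^2f_m(w)$. We obtain the product-rule expansions of the Hessian and gradient of $g^{\mathsf T}M_0(\nabla^2f_1)\cdots M_{k-1}(\nabla^2f_k)g$. Averaging over $g$ turns this function into $f$. So both estimates are unbiased.

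Under the same conditioning,
\[
\E\|X_{ij}\|^2\le16\Lambda^{-8}\,\|\bl_i\|_\infty^2\|\br_j\|_\infty^2\;a_i^2a_j^2\,4^{j-i}\prod_{i<m<j}\|A_m\|^2 .
\]
For a fixed matrix $M$, Hoeffding's inequality and $d\le e^\Lambda$ give $(\E\|Mg\|_\infty^4)^{1/4}=O(\sqrt\Lambda\,\|M\|)$. Average over $g$ using Cauchy--Schwarz, and then over the independent $A_m$. This gives $\E\|X_{ij}\|^2=O(\Lambda^{-6}\bar a^2)$. The same calculation bounds $\E\|D_i''\|^2$, and Minkowski's inequality proves the bound for the Hessian estimate. For the gradient estimate use $\|\bl_i\|_\infty|\br_i|\le2^kd\prod_{m\ne i}\|A_m\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:action}]
Put $\Gamma_{r,0}=\Phi$. For $j\ge1$ define
\begin{equation}\label{eq:recursion}
\Gamma_{r,j}=\frac r2\int_0^1\sum_{k=1}^j(-1)^k\sum_{\substack{j_1,\dots,j_k\ge0\\ j_1+\dots+j_k=j-k}}
\tr\bigl[\Pi(\nabla^2\Gamma_{sr,j_1})\Sigma_{sr}\cdots\Sigma_{sr}(\nabla^2\Gamma_{sr,j_k})\bigr]\,ds ,
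\end{equation}
and let $\Gamma_r=\sum_{j=0}^{3\Lambda}\Gamma_{r,j}$. This is a real polynomial with $\Gamma_0=\Phi$.

\emph{Bounds.} We claim that for $|r|\le2$ and $j\le3\Lambda$, the polynomial $\Gamma_{r,j}$ has a $(\Lambda^4-j\Lambda^2,\,\alpha4^{-j})$-estimator. For $j=0$, evaluate $\nabla^2\Phi$ exactly and use that the schedule is good. For $j\ge1$, draw $s$ uniformly from $[0,1]$ and apply Lemma~\ref{lem:loop} to every term of \eqref{eq:recursion}. There are $\binom{j-1}{k-1}$ terms with $k$ factors, and the sum of their values of $\bar a$ is
\[
\sum_{k=1}^j\binom{j-1}{k-1}(2\alpha)^k4^{-(j-k)}=8\alpha4^{-j}(1+8\alpha)^{j-1}\le16\alpha4^{-j}.
\]
The resulting estimator has $L^2$ norm at most $O(j^2\Lambda^{-3})\cdot16\alpha4^{-j}\le\alpha4^{-j}$. This proves the claim.

All these domains contain $\cB$, so summing over $j$ gives $\|A\|\le\frac43\alpha$. For $j\ge1$, the same sum shows that $|\Gamma_{r,j}|\le d$ on $\cB$, and that the gradient estimate has $L^2$ norm at most $jd$. Also $\Phi(0)=0$ and $\nabla\Phi(0)=0$, so $\Phi$ and $\nabla\Phi$ are at most $e^{O(\Lambda)}$ on $\cB$. This proves item 1 and the moment bound in item 3.

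\emph{The equation.} Let $r\in[0,1]$, so that $\|\Sigma_r\|\le1$. Expand
\[
\tfrac12\tr[\Pi A(I+\Sigma_rA)^{-1}]=-\tfrac12\sum_{k\ge1}(-1)^k\tr[\Pi A(\Sigma_rA)^{k-1}],\qquad A=\sum_{j\le3\Lambda}\nabla^2\Gamma_{r,j}.
\]
By \eqref{eq:recursion}, the terms with $\sum_i(j_i+1)\le3\Lambda$ cancel $\partial_r\Gamma_r$ exactly. The remaining terms have total modulus at most
\[
\frac d2\,2^{-3\Lambda}\sum_{k\ge1}\Bigl(\sum_{j\ge0}2^{j+1}\alpha4^{-j}\Bigr)^k\le d\,2^{-3\Lambda}\le e^{-\Lambda}.
\]

\emph{Cost.} Among the tuples in \eqref{eq:recursion}, the value $j-m$ occurs at most $m2^{m-1}\le4^{m-1}$ times in total. So the total number $n_j$ of calls made at order $j$ satisfies $n_j\le1+\sum_{m=1}^j4^mn_{j-m}$, which gives $n_j\le9^j$. Apart from its recursive calls, each call is fast. Let $t_*=\Lambda^{O(1)}$ bound the depth of this local computation.

Start each recursive call as soon as its argument is available. By the last sentence of Lemma~\ref{lem:loop}, a chain of dependent calls made at order $j$ consists either of one call of order at most $j-1$, or of two calls of orders $j_i,j_m$ with $j_i+j_m\le j-2$. By induction, the depth at order $j$ is at most $(j+1)t_*$. Since $j\le3\Lambda$, the whole computation is fast.
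\end{proof}

\subsection{Correctness of the Decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
\emph{Step 1: extension to $\R^d$.} Write $\Gamma_r=\sum_mr^m\Gamma^{[m]}$. Cauchy's estimate on $|r|=2$ shows that on $\cB$ the coefficient $\Gamma^{[m]}$ has Hessian norm at most $\frac43\alpha2^{-m}$, and value and gradient at most $2^{-m}e^{O(\Lambda)}$. Extend each coefficient by Fact~\ref{fact:wells}, and call the resulting sum $\widetilde\Gamma_r$. It agrees with $\Gamma_r$ to first order on $\cB$. For $r\in[0,1]$ its gradient is $8\alpha$-Lipschitz, and $|\partial_r\widetilde\Gamma_r(w)|\le e^{O(\Lambda)}(1+|w|^2)$. The extension is used only in the analysis.

\emph{Step 2: Legendre transform.} For $r\in[0,1]$ define
\[
u_r(Y)=\min_{v\in\R^d}\Bigl\{\widetilde\Gamma_r(Y-\Sigma_r^{1/2}v)+\tfrac12|v|^2\Bigr\}.
\]
The objective is strongly convex. At the minimizer, the point $w=w_r(Y)=Y-\Sigma_r^{1/2}v$ is the unique solution of
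\[
w+\Sigma_r\nabla\widetilde\Gamma_r(w)=Y,
\]
and $v=\Sigma_r^{1/2}\nabla\widetilde\Gamma_r(w)$. The envelope theorem gives
\[
\nabla u_r(Y)=\nabla\widetilde\Gamma_r(w),\qquad
\partial_ru_r(Y)=(\partial_r\widetilde\Gamma_r)(w)-\tfrac12|\Pi\nabla u_r(Y)|^2\quad(r>0).
\]
It follows that $w_r$ is $2$-Lipschitz, $\nabla u_r$ is $9\alpha$-Lipschitz, and $|\nabla u_r(0)|\le e^{O(\Lambda)}$. If $w$ is interior to $\cB$, then $\nabla^2u_r=A(I+\Sigma_rA)^{-1}$ with $A=\nabla^2\Gamma_r(w)$. Consider the residual
\[
\mathcal E_r=\partial_ru_r+\tfrac12|\Pi\nabla u_r|^2+\tfrac12\tr[\Pi\nabla^2u_r],
\]
defined almost everywhere. By item 2 of Lemma~\ref{lem:action},
\begin{equation}\label{eq:residual}
|\mathcal E_r|\le e^{-\Lambda}\ \text{ if }w\in\operatorname{int}\cB,\qquad|\mathcal E_r|\le e^{O(\Lambda)}(1+|w|^2)\ \text{ in general.}
\end{equation}

\emph{Step 3: the point $w$ stays in the box.} Fix $x$, write $b=b(x)$, and let
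\[
m_r(x)=\iint\nu_\eta(x)\,\varphi(\xi)\varphi(\eta)\,e^{u_r(b+\sqrt r\xi,\,\eta)}\,d\xi\,d\eta .
\]
Let $\E_r$ and $\Pr_r$ refer to the normalized integrand. It is strongly log-concave, by Lemma~\ref{lem:smooth} and Step 2. Put $Y=(b+\sqrt r\xi,\eta)$. The two halves of $w=w_r(Y)$ are
\[
w'=b+\sqrt r\,(\xi-\sqrt r\,\nabla_yu_r),\qquad w''=\eta-\nabla_\eta u_r.
\]
The identity $\E\nabla U=0$ of Fact~\ref{fact:lc} gives $\E_rw'=b$ and $\E_rw''=\E_r\nabla_\eta\log\nu_\eta(x)$. So every coordinate of $w$ has mean in $[-1,1]$ and is $2$-Lipschitz in $(\xi,\eta)$. Hence
\begin{equation}\label{eq:box}
{\Pr}_r[w\notin\operatorname{int}\cB]\le2de^{-(\Lambda-1)^2/16}=e^{-\Omega(\Lambda^2)},\qquad\E_r|w|^4\le e^{O(\Lambda)}.
\end{equation}

\emph{Step 4: the mass is conserved.} The function $m_r(x)$ is continuous on $[0,1]$. For $r>0$, differentiate under the integral and integrate by parts in $\xi$. Both steps are justified by the Gaussian tails and the Lipschitz bound on $\nabla u_r$. We get
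\[
\partial_r\log m_r(x)=\E_r\Bigl[\partial_ru_r+\frac{\langle\xi,\nabla_yu_r\rangle}{2\sqrt r}\Bigr]=\E_r\mathcal E_r .
\]
By \eqref{eq:residual}, \eqref{eq:box} and Cauchy--Schwarz, this has modulus at most $2e^{-\Lambda}$. Thus $m_1(x)=(1+O(e^{-\Lambda}))m_0(x)$.

At $r=0$ we have $\Gamma_0=\Phi$ and $\Sigma_0=I-\Pi$. Therefore $w_0(b,\eta)\in\cB$ if and only if $\|\eta-\delta(b)\|_\infty\le\Lambda$. In that case $w_0(b,\eta)=(b,\eta-\delta(b))$, and
\[
u_0(b,\eta)=\langle\eta-\delta(b),\delta(b)\rangle+\tfrac12|\delta(b)|^2,\qquad\text{so}\qquad\varphi(\eta)e^{u_0(b,\eta)}=\varphi(\eta-\delta(b)).
\]
So the integrals over $\eta$ that define $m_0(x)$ and $\pi(x)$ agree on this event. The event carries all but an $e^{-\Omega(\Lambda^2)}$ fraction of $m_0(x)$, by \eqref{eq:box}. The same is true of $\pi(x)$. Indeed, its integrand is strongly log-concave in $\eta$, and under it $\E[\eta-\delta(b)]=\E\nabla_\eta\log\nu_\eta(x)$ has coordinates in $[-1,1]$. Hence, uniformly in $x$,
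\[
m_1(x)=(1+O(e^{-\Lambda}))\,\pi(x).
\]
Take $u=u_1$. Substituting $y=b+\xi$ shows that $m_1(x)=\int\varphi(Y)e^{u(Y)+\ell_x(Y)}dY$. This is proportional to $\int\pi^Y(x)\varrho(Y)\,dY$, which proves item 1.

\emph{Step 5: the drift.} Let $\clip$ be the projection of $\R^d$ onto $\cB$. The map $\nabla\Gamma_1\circ\clip$ is $2\alpha$-Lipschitz and bounded by $e^{O(\Lambda)}$. Define $F(Y)$ as the unique solution of
\[
F=\nabla\Gamma_1\bigl(\clip(Y-F)\bigr).
\]
Then $F$ is $3\alpha$-Lipschitz. If $w_1(Y)\in\cB$, then $\nabla u(Y)$ solves this equation, so $F(Y)=\nabla u(Y)$. In general $|F-\nabla u|\le e^{O(\Lambda)}(1+|w_1|)$. The density $\varrho$ is a mixture over $x$ of the laws of $Y$ under $\Pr_1$. So \eqref{eq:box} gives $\E_\varrho|F-\nabla u|\le e^{-2\Lambda}$, which completes item 2.

To compute $\widehat F(Y)$, iterate the fixed-point equation $O(\Lambda)$ times, starting from $0$. In each iteration replace $\nabla\Gamma_1$ by the real part of the average of $e^{O(\Lambda)}$ independent estimates from Lemma~\ref{lem:action}, enough to make the expected error at most $e^{-3\Lambda}$. Each iteration multiplies the previous error by at most $2\alpha$. This proves item 3.
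\end{proof}

\section{Parallel Implementation}

\begin{theorem}[formal version of Theorem~\ref{thm:informal}]\label{thm:formal}
Fix $p$ and $q$. Consider the dynamics \eqref{eq:rule}, where $H$ satisfies Condition~\ref{cond} and $G$ has maximum degree $\Delta$. Let $L=1+\Delta+\lambda+\gamma^2$. There is a parallel algorithm that, given an initial configuration, $T>0$ and $0<\varepsilon\le1/2$, outputs a trajectory whose law is within total variation distance $\varepsilon$ of the law of the dynamics on $[0,T]$. On every run, its depth and work are at most
\[
(1+LT)\,\log^{O(1)}\bigl(nL(T+2)/\varepsilon\bigr)\qquad\text{and}\qquad\bigl(nL(T+2)/\varepsilon\bigr)^{O(1)},
\]
where the implied constants depend only on $p$ and $q$.
\end{theorem}

\begin{proof}
Divide $[0,T]$ into at most $1+LT\Lambda^{17p}$ windows of length at most $\tau$. Run Algorithm~\ref{alg} on them in order, starting each from the final configuration of the previous one. A window that aborts is treated as having no updates.

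By Lemmas~\ref{lem:good}, \ref{lem:smooth} and \ref{lem:converge}, each window is simulated with error $O(e^{-\Lambda})$, whatever its starting configuration. By the Markov property these errors add, and their sum is at most $\varepsilon$ when $C_0$ is large.

It remains to check that each window is fast. The tensors $\cJ^{(k)}$ and the polynomial $\Phi$ have $e^{O(\Lambda)}$ coefficients, each a sum of $e^{O(\Lambda)}$ terms. At most $2\Lambda+1$ clock rings need to be generated per site. Sorting them and finding connected components are fast. Each of the $K=O(\Lambda)$ iterations consists of $e^{O(\Lambda)}$ parallel fast evaluations, followed by parallel sums. The Hessian requirement for a good schedule is never tested. Its failure affects the output distribution, which we have accounted for, but not the cost.
\end{proof}

\section{Applications}

In this section $q=2$ and configurations are written $x\in\{\pm1\}^V$. Let $\partial_uf(x)=\frac12(f(x^{u\to+})-f(x^{u\to-}))$. The matrix $A(x)=(\partial_u\partial_vH(x))_{u,v}$ equals $J^x/4$.

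\subsection{Application for Small Signed Influence}

Rapid mixing under a small bound on $\|A(x)\|$ was established in~\cite{ABXY24,AJKPV24}. We need logarithmic continuous time, so we include a short gradient estimate. The argument is of the standard Bakry--\'Emery type~\cite{BGL14}; an integrated form of it is used for Ising models in~\cite{Wan26}.

\begin{lemma}\label{lem:mix}
If $\|A(x)\|\le1/4$ for all $x$, then the Glauber dynamics at time $t$, from any start, is within total variation distance $n^{3/2}e^{-t/4}$ of $\mu$.
\end{lemma}

\begin{proof}
Put $h_v=\partial_vH$ and $m_v=\tanh h_v$. The flip rate at $v$ is $c_v=(1-x_vm_v)/2$, and the generator is $\mathcal L=\sum_v(m_v-x_v)\partial_v$. Let $f_t=e^{t\mathcal L}f$, let $g_u=\partial_uf_t$, and let $M_{uv}=\partial_um_v$. The discrete product rule gives
\[
\partial_tg_u=\mathcal Lg_u-g_u+\sum_vM_{uv}(g_v-2x_u\partial_vg_u).
\]
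Also $\mathcal L(g_u^2)-2g_u\mathcal Lg_u=4\sum_vc_v(\partial_vg_u)^2$. Completing the square in each $\partial_vg_u$ yields
\[
(\partial_t-\mathcal L)|g|^2\le\Bigl(-2+2\|M\|+\max_u\sum_v\frac{M_{uv}^2}{c_v}\Bigr)|g|^2 .
\]
By the mean value theorem, $M_{uv}=A_{uv}\sech^2(h_v+s_{uv})$ with $|s_{uv}|\le2|A_{uv}|\le\frac12$. Therefore $|M_{uv}-A_{uv}\sech^2h_v|\le2A_{uv}^2$. The rows of $A$ have squared norm at most $\frac1{16}$, so $\|M\|\le\frac14+\frac18$. Also $\sech^2(h_v+s_{uv})\le e\sech^2h_v\le4ec_v$, so $\sum_vM_{uv}^2/c_v\le e/4$.

The bracket is thus at most $-\frac12$, and the maximum principle gives $\max|\nabla f_t|\le e^{-t/4}\max|\nabla f|$. For an indicator $f$ we have $|\nabla f|\le\sqrt n/2$, so any two values of $f_t$ differ by at most $n^{3/2}e^{-t/4}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
For sampling, combine Lemma~\ref{lem:mix} with Theorem~\ref{thm:formal}, taking $\gamma=\lambda$ and $T=O(\log(n/\varepsilon))$.

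For counting, write the multilinear polynomial $H$ as $H_1+H_2$, where $H_1$ is its affine part. Taylor's theorem at $0$ gives $|H_2|\le n$ on the cube. Each Hamiltonian $H_1+(j/n)H_2$, for $0\le j\le n$, satisfies the hypothesis, and the partition function at $j=0$ is explicit. The ratio of consecutive partition functions is an expectation of $e^{H_2/n}\in[1/e,e]$. Estimate all $n$ ratios in parallel, each from $\operatorname{poly}(n/\varepsilon)$ independent samples of accuracy $1/\operatorname{poly}(n/\varepsilon)$.
\end{proof}

\subsection{Application for Spin Glasses}

\begin{proof}[Proof of Corollary~\ref{cor:glass}]
Fix $x$ and a unit vector $a$. The variable $a^{\mathsf T}A(x)a$ is a centered Gaussian. By Cauchy--Schwarz its variance is at most
\[
\sum_k\frac{\beta_k^2\,k!}{n^{k-1}}\,k(k-1)\sum_{|I|=k}\ \sum_{u\ne v\in I}a_u^2a_v^2\le\frac1n\sum_kk^4\beta_k^2 .
\]
Take a union bound over the $2^n$ configurations and a $\frac14$-net of the sphere of size at most $9^n$. With probability $1-e^{-n}$, Condition~\ref{cond} holds with $\lambda=\gamma=O\bigl((\sum_kk^4\beta_k^2)^{1/2}\bigr)=O(1)$. Theorem~\ref{thm:formal} now gives item 1.

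For items 2 and 3 we use the following worst-start mixing bounds, each valid with probability $1-o(1)$ over the disorder.
\begin{itemize}
\item In the regime of item 2, the discrete-time dynamics mixes to distance $\varepsilon$ in $O(n\log(n/\varepsilon))$ steps~\cite{AJKPV24}.
\item The same bound holds for the SK model with fixed $\beta<1/2$ and any external field~\cite{Wan26}.
\item For the SK model with fixed $\beta<1$ and $h=0$, the continuous-time dynamics mixes to distance $1/4$ in time $O_\beta(\log n)$~\cite{OAI26}.
\end{itemize}
By Poisson concentration in the first two cases and submultiplicativity in the third, continuous time $T=O(\log^2(n/\varepsilon))$ suffices to reach distance $\varepsilon/2$. Apply item 1 with this $T$ and error $\varepsilon/2$.
\end{proof}

\section{Conclusion and Open Problems}

For Glauber dynamics with interactions of bounded arity, a bound on the signed interaction matrix suffices for parallel simulation with polylogarithmic depth per unit time. For spin glasses this removes a polynomial factor from the depth at every temperature. It also turns each known near-linear mixing bound for these models into an \RNC{} sampler.

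\paragraph{Open problems.}
\begin{itemize}
\item The natural final statement would cover arbitrary update rules given by an oracle, assuming only that the signed Jacobian of the update probabilities has bounded spectral norm at every configuration. We have neither proved nor refuted it. We use bounded arity to control higher derivatives in Lemma~\ref{lem:good}, and analyticity of the heat-bath rule in Lemma~\ref{lem:smooth}. The second use excludes Metropolis chains.
\item Can the simulation under Condition~\ref{cond} be made exact, or be carried out with near-linear work?
\item Can the term $\gamma^2$ be dropped? For the SK model this would reduce the dependence of the depth on $\beta$ from quadratic to linear.
\end{itemize}

\end{document}
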